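\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\usepackage[a4paper,margin=2.5cm]{geometry}

\newcommand{\E}{\mathbb{E}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\id}{\mathrm{Id}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\eps}{\varepsilon}
\numberwithin{equation}{section}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}

\title[Local circular law for log-concave random matrices]{Local circular law
and universality for random matrices with unconditional log-concave distribution}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $A$ be a real $n\times n$ random matrix whose law is log-concave, isotropic,
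and unconditional in some orthonormal basis of $\R^{n\times n}$. For the
canonical basis, Adamczak and Chafa\"{\i} proved that $n^{-1/2}A$ obeys the
circular law. We show, for every basis, that the circular law holds down to the
optimal scale $n^{-1/2+\eps}$ with the optimal error, edge included, that the
spectral radius is within $n^{-1/2+\eps}$ of one, and that the eigenvectors are
delocalized. We also show that at every point of the closed unit disc the local
eigenvalue statistics are asymptotically those of the real Ginibre ensemble. No
independence, decay of dependence or matching of fourth moments is assumed.
\end{abstract}

\maketitle

\section{Introduction}

The spectral measure of an $n\times n$ matrix $X$ with eigenvalues
$\lambda_1,\ldots,\lambda_n$ is $\nu_X=\frac1n\sum_i\delta_{\lambda_i}$. Random
matrices obey the circular law when $\nu_X$ approaches the uniform law on the
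unit disc. The eigenvalues are then about $n^{-1/2}$ apart, and two finer
questions arise. Does the law hold on all discs of radius much larger than
$n^{-1/2}$? Is the picture on the scale $n^{-1/2}$ the same as for Gaussian
entries?

For i.i.d.\ entries the circular law is due to Girko, Bai, and Tao and Vu
\cite{Girko,Bai,TV10}. Under moment assumptions both questions have positive
answers. The local law was obtained in \cite{BYY,Yin} and extended to independent
entries of comparable variances in \cite{AEK18,AEK21}. Universality was proved
under four matching moments in \cite{TV15}, and then without this condition at
the edge \cite{CESedge} and in the bulk \cite{MO,Osman,DY}. For dependent
entries, Alt and Kr\"uger \cite{AK} proved a local law when the dependence decays
with the distance between the entries.

Log-concave laws need not have any such decay. The circular law is known for
independent unconditional log-concave rows \cite{Ada}, and Adamczak and
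Chafa\"{\i} \cite{AC} proved it when the whole matrix is log-concave, isotropic
and unconditional. The smallest singular value of the latter model was studied in
\cite{FLM}. Bao and Xu \cite{BX} obtained local results for Hermitian sample
covariance matrices with independent log-concave columns. We know of no local law
or universality result for the model of \cite{AC}. We prove both, for a larger
class of matrices.

A random vector in $\R^N$ is \emph{isotropic} if it has mean zero and identity
covariance. Such a vector is \emph{log-concave} if its density is $e^{-V}$ with
$V\colon\R^N\to\R\cup\{+\infty\}$ convex. It is \emph{unconditional} if its law
is invariant under sign changes of the coordinates. Put $N=n^2$. We call a random
matrix \emph{admissible} if it has the form
\[
X=\frac1{\sqrt n}\sum_{k=1}^Nx_kE_k,
\]
where $x$ is isotropic, log-concave and unconditional, and $E_1,\ldots,E_N$ is
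any Hilbert--Schmidt orthonormal basis of $\R^{n\times n}$. The canonical basis
gives the model of \cite{AC}. Other bases give, for instance, the uniform law on
an arbitrarily rotated cube or $\ell_p$ ball. A standard Gaussian vector $x$
gives, in every basis, the real Ginibre matrix, which we denote by $W$.

\begin{theorem}[Local circular law]\label{thm:local}
Let $\eps,D,R>0$ and $q>1$. For $n\ge n_0(\eps,D,R,q)$, every admissible $X$ and
every deterministic unit vector $b\in\C^n$, the following hold with probability
at least $1-n^{-D}$.
\begin{itemize}
\item[(a)] For all $C^2$ functions $f$ supported in $\{|z|\le R\}$,
\[
\Big|\int f\,d\nu_X-\frac1\pi\int_{|z|\le1}f(z)\,dz\Big|
\le n^{-1+\eps}\|\Delta f\|_{L^q}.
\]
\item[(b)] $\big|\max_i|\lambda_i|-1\big|\le n^{-1/2+\eps}$.
\item[(c)] Every unit eigenvector $v$ of $X$ satisfies
$|\langle b,v\rangle|\le n^{-1/2+\eps}$.
\end{itemize}
\end{theorem}

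For a bump function of width $r\ge n^{-1/2}$ we have
$\|\Delta f\|_{L^q}\le Cn^{1-1/q}$. So (a), with $q$ close to one, gives the
smoothed number of eigenvalues in any such disc up to an error $n^{2\eps}$. Up to
the factors $n^\eps$, the three bounds cannot be improved even for $W$. By the
Borel--Cantelli lemma, (a) contains the main theorem of \cite{AC}.

\begin{theorem}[Universality in the bulk and at the edge]\label{thm:univ}
Fix $z_0$ with $|z_0|\le1$ and a real function $\varphi$ of the following kind.
If $z_0\notin(-1,1)$, then $\varphi\in C_c^\infty(\C)$. If $z_0\in(-1,1)$, then
$\varphi=\varphi_0\mathbf 1_\R+\varphi_1$ with $\varphi_0\in C_c^\infty(\R)$ and
$\varphi_1\in C_c^\infty(\C\setminus\R)$. Put
$L(X)=\sum_j\varphi(\sqrt n(\lambda_j-z_0))$. Then, uniformly over admissible
$X$,
\[
\E e^{iL(X)}-\E e^{iL(W)}\longrightarrow0\qquad\text{as }n\to\infty.
\]
\end{theorem}

Thus the rescaled eigenvalues near $z_0$ converge in law to the same point
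process as those of $W$, described in \cite{BS}. At a real point of the bulk,
the real and the non-real eigenvalues are recorded separately, as in
\cite{Osman}.

The symmetry assumption cannot simply be dropped. It is noted in \cite{AC} that
the circular law itself may then fail. Theorem \ref{thm:local} can fail even for
independent log-concave $x_k$. To see this, take a Steiner triple system on $n$
points. For each triple $a<b<c$, include
$(e_ae_b^T+e_be_c^T+e_ce_a^T)/\sqrt3$ in the basis, with a centered exponential
coefficient. Let the other coefficients be Gaussian. Then $\E\Tr X^3$ is of order
$\sqrt n$, whereas (a) and (b) would make it $O(n^\eps)$. We do not address
whether general isotropic log-concave matrices have universal local statistics.

We use Girko's Hermitization and compare $X$ with $W$ along the
Ornstein--Uhlenbeck flow, as in \cite{CESedge}. Because the $x_k$ are dependent,
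the comparison error for a function $\Phi$ involves all $N^2$ derivatives
$\partial_j^2\partial_k^2\Phi$, and bounding them one by one loses at least a
factor $n$. We show that the error is controlled by the \emph{nuclear norm} of
this array. For functions of resolvents the array is a sum of Gram matrices, so
this norm costs no more than the $N$ diagonal terms of the independent case.

Several earlier ideas enter. Our use of sign symmetries together with a spectral
gap is in the spirit of Klartag \cite{Klartag}. The induction on scales is a
self-consistent comparison in the sense of Knowles and Yin \cite{KY}. Resolvent
bounds in terms of Hilbert--Schmidt norms appear for Wigner matrices in
\cite{CESrank}. In the bulk, the last step is Osman's theorem \cite{Osman} on
matrices with a Gaussian component.

\subsection*{Outline}
Section \ref{sec:facts} collects the results we quote, and Section
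\ref{sec:comparison} proves the comparison principle. In Section
\ref{sec:reduction} we deduce both theorems from five lemmas, which are proved in
Sections \ref{sec:resolvent} and \ref{sec:singular}.

\subsection*{Notations}
Constants $C,c>0$ may change from line to line and may depend on fixed parameters
such as $R$. They do not depend on $n$, the basis or the law of $x$. We write
$\|\cdot\|$, $\|\cdot\|_\HS$ and $\|\cdot\|_1$ for the operator, Hilbert--Schmidt
and nuclear norms, $s_1\ge\cdots\ge s_n$ for singular values, and $\preceq$ for
the order on Hermitian matrices. We put $\tr=n^{-1}\Tr$, $\ell=\log^2n$ and
$\widehat B=\left(\begin{smallmatrix}0&B\\B^*&0\end{smallmatrix}\right)$.

An event is \emph{overwhelming} if its probability is at least $1-n^{-D}$ for
every $D$ and all large $n$. We write $\xi\prec a$ if $|\xi|\le n^\eps a$ is
overwhelming for every $\eps>0$. Both notions are uniform over admissible laws
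and over the parameters present. For quantities with polynomially bounded
moments, a bound $\prec$ can be integrated. For quantities with polynomially
bounded Lipschitz constant in a parameter, it holds for all values of the
parameter simultaneously, by a net argument. We use both facts freely.

Let $g$ be a standard Gaussian vector independent of $x$, and put
$x^t=e^{-t}x+\sqrt{1-e^{-2t}}\,g$ for $t\in[0,\infty]$. The corresponding matrix
$X_t=e^{-t}X+\sqrt{1-e^{-2t}}\,W$ is admissible. So every bound proved for $X$
holds uniformly for all $X_t$.

\section{Basic facts on log-concave measures and Gaussian matrices}
\label{sec:facts}

We need three properties of the vector $x$. They are also collected in
\cite[Section 2]{AC}.

\begin{theorem}[Unconditional log-concave vectors]\label{thm:lc}
Let $x\in\R^N$ be isotropic, log-concave and unconditional.
\begin{itemize}
\item[(i)] For $|\theta|=1$, the density of $\langle x,\theta\rangle$ is at most
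$C$, and $\p(|\langle x,\theta\rangle|\ge u)\le2e^{-cu}$.
\item[(ii)] {\rm\cite{Klartag}} For smooth $f$,
$\operatorname{Var}f(x)\le C\log^2(N+1)\,\E|\nabla f(x)|^2$. Hence
$\p(|f(x)-\E f(x)|\ge u)\le2e^{-cu/\log(N+1)}$ if $f$ is $1$-Lipschitz.
\item[(iii)] {\rm\cite{Latala}} For every norm, $\E\|x\|\le C\,\E\|\mathcal E\|$,
where $\mathcal E$ has i.i.d.\ symmetric exponential coordinates of variance one.
\end{itemize}
\end{theorem}

The logarithm in (ii) has recently been removed \cite{MZ,BKL}, but we do not need
this. Put $U(z)=(|z|^2-1)/2$ for $|z|\le1$ and $U(z)=\log|z|$ otherwise. Thus
$\Delta U=2\cdot\mathbf 1_{\{|z|\le1\}}$.

\begin{theorem}[Shifted Ginibre matrices]\label{thm:gin}
Fix $R,K,\eps,\omega>0$, let $|z|\le R$, and write $s_i=s_i(W-z)$.
\begin{itemize}
\item[(i)] We have $\sum_i\log(s_i^2+n^{-2})-2nU(z)\prec1$, and for
$1/n\le\eta\le1$,
\[
\sum_i\frac{\eta^2}{s_i^2+\eta^2}\prec
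1+n\eta\big(\eta^{1/3}+(1-|z|)_+^{1/2}\big).
\]
\item[(ii)] If $|z|\ge1+n^{-1/2+\eps}$, then $s_n\ge n^{-3/4}$ is overwhelming.
\item[(iii)] If $||z|-1|\le Kn^{-1/2}$, then $\p(s_n\le n^{-7/8})\le Cn^{-1/10}$.
\item[(iv)] Let $|z|\le1-\omega$, and let $u_i,v_i$ be the unit left and right
singular vectors for the $i$-th smallest singular value. Then
$\langle u_i,v_j\rangle\prec n^{-1/2}+\delta_{ij}\,i/n$ for $i,j\le cn$.
\end{itemize}
\end{theorem}

Parts (i) and (ii) are the usual consequences of the optimal local law for
$\widehat{W-z}$ and of its improvement outside the spectrum; see Theorem 5.2 in
each of \cite{AEK18,AEK21}. Part (iii) is a weak form of the main bound of
\cite{CESlsv}. Part (iv) is the thermalization theorem for singular vectors of
\cite{CEHS}, with the identity as observable.

For the next result put $t_*=n^{-1/200}$ and $\sigma^2=1-e^{-2t_*}$. For a real
$n\times n$ matrix $A$ let $G_z(\eta)=(\widehat{A-z}-i\eta)^{-1}$, and write its
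two diagonal blocks as $i\eta\widetilde Q_z(\eta)$ and $i\eta Q_z(\eta)$. Let
$\mathsf F=\left(\begin{smallmatrix}0&\id\\0&0\end{smallmatrix}\right)$ and
$\mathsf S=\left(\begin{smallmatrix}\id&0\\0&-\id\end{smallmatrix}\right)$. Given
$\omega,C_0>0$, call $A$ \emph{regular} if $\|A\|\le C_0$ and, for
$|z|^2,|z'|^2<1-\omega$, $\eta,\eta'\in[n^{-1/100},10]$ and
$B,B'\in\{\id,\mathsf F,\mathsf F^*\}$,
\begin{gather}
\eta\tr Q_z(\eta),\ \eta^3\tr Q_z(\eta)^2\in[C_0^{-1},C_0],\qquad
|\tr G_z(\eta)BG_{z'}(\eta')B'|\le C_0,\label{eq:reg1}\\
\eta^2\tr Q_z(\eta)Q_{\bar z}(\eta)\ge\frac{C_0^{-1}}{(\Im z)^2+\eta},\qquad
|\tr G_z(\eta)\mathsf SG_{\bar z}(\eta)\mathsf S|\le\frac{C_0}{(\Im z)^2+\eta},
\label{eq:reg2}\\
\eta\eta'\tr\widetilde Q_z(\eta)Q_{z'}(\eta')\ge
\frac{C_0^{-1}\min(\eta,\eta')}{|z-z'|^2+\max(\eta,\eta')}.\label{eq:reg3}
\end{gather}
The last inequality is required for all $z'\in\C$ and
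$n^{-1/100}\le\eta'\le10\|A\|$. Given $z_0$, let $\eta$ solve
$\sigma^2\tr Q_{z_0}(\eta)=1$. With $Q,\widetilde Q$ taken at $(z_0,\eta)$, put
\[
\varsigma(A)=\eta^2\tr Q\widetilde Q+\frac{|\tr Q^2(A-z_0)|^2}{\tr Q^2}.
\]

\begin{theorem}[Matrices with a Gaussian component]\label{thm:osman}
Fix $|z_0|<1-\omega$. Let $A=A_n$ be deterministic and regular. Center the
eigenvalues of $A+\sigma W$ at $z_0$ and dilate them by $\sqrt{n\varsigma(A)}$.
Their correlation functions converge, locally uniformly outside a null set, to
the bulk limits for $W$. For real $z_0$ these are the mixed correlation functions
on $\R$ and on the open upper half-plane. Moreover, for suitable $C_0$, the
matrix $e^{-t_*}W$ is regular with probability tending to one, and
$\varsigma(e^{-t_*}W)\to1$ in probability.
\end{theorem}

This is Theorem 2.1 of \cite{Osman}, together with the verification of its
hypotheses in the proof of Theorem 2.2 there. The factor $e^{-t_*}$ only rescales
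$z$ and $\eta$. The limiting processes are determinantal or Pfaffian with locally
bounded kernels. They are therefore determined by their moments, and the
convergence also holds in law.

\begin{lemma}[Random conjugation]\label{le:haar}
Let $O$ be uniform on $SO(n)$, $n\ge5$. If $B$ is real and traceless and $P$ is
any complex matrix, then
$\|\Tr(POBO^T)\|_{L^p}\le C_p\|P\|_\HS\|B\|_\HS/n$.
\end{lemma}

\begin{proof}
We may assume that $B$ is symmetric or antisymmetric. The function is then a
matrix coefficient of an irreducible representation of dimension at least
$n^2/4$, and Schur orthogonality gives the case $p=2$. It is also an
eigenfunction of the Laplacian with eigenvalue $O(n)$. The logarithmic Sobolev
constant of $SO(n)$ is $O(1/n)$, so hypercontractivity \cite[Chapter 5]{BGL}
bounds its $L^p$ norm by $C_p$ times its $L^2$ norm.
\end{proof}

\section{A comparison principle}\label{sec:comparison}

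Consider all ways of writing an $N\times N$ array as
$S_{jk}=\langle\xi_j,\zeta_k\rangle$ in a Hilbert space. The factorization norm
and the nuclear norm of $S$ are
\[
\gamma_2(S)=\inf\,\max_j|\xi_j|\max_k|\zeta_k|,\qquad
\|S\|_1=\inf\Big(\sum_j|\xi_j|^2\sum_k|\zeta_k|^2\Big)^{1/2}.
\]
Clearly $\|S\|_1\le N\gamma_2(S)$. Taking tensor products of the vectors gives
$\|S\circ S'\|_1\le\gamma_2(S)\|S'\|_1$ for the entrywise product.

Call a smooth function $f$ on $\R^N$ \emph{tame} if $f$ and its derivatives of
order at most four are bounded by $(n+|y|)^C$. Given $y\in\R^N$ and
$s\in[-\ell,\ell]^N$, let $f_s^{a,b}$ be the array with entries
$\partial_j^a\partial_k^bf(y+s_je_j)$. We define two seminorms, depending on $y$,
by
\[
[f]_\infty=\sup n^{(a+b)/2}\gamma_2(f_s^{a,b}),\qquad
[f]_1=\sup n^{(a+b)/2}N^{-1}\|f_s^{a,b}\|_1.
\]
The suprema run over $s$ and over $a,b\in\{0,1,2\}$, not both zero. Note that
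$\|f_s^{2,2}\|_1\le[f]_1\le[f]_\infty$. For real $f$, the chain rule and the
bound on entrywise products give
\begin{equation}\label{eq:chain}
[\phi\circ f]_1\le C\sum_{r=1}^4[f]_1[f]_\infty^{r-1}
\sup\big\{|\phi^{(r)}(w)|\colon|w-f(y)|\le\ell n^{-1/2}[f]_\infty\big\}.
\end{equation}

\begin{proposition}[Nuclear norm comparison]\label{prop:stein}
Let $\Phi$ be tame and $\eps,D>0$. For large $n$ and all $t>0$,
\[
\Big|\frac d{dt}\E\Phi(x^t)\Big|\le n^\eps\,\E\,[\Phi]_1(x^t)+n^{-D}.
\]
\end{proposition}

\begin{proof}
Write $y=x^t$. The derivative equals
$\sum_k\E(\partial_k^2\Phi-y_k\partial_k\Phi)(y)$. For $\theta\in[-1,1]$ put
\[
S^\theta_{jk}=\partial_j^2\partial_k^2\Phi(y+(\theta-1)y_je_j).
\]
On the overwhelming event $\|y\|_\infty\le\ell/2$ we have
$\|S^\theta\|_1\le[\Phi]_1(y)$. A smooth function $h$ of one variable satisfies
\[
\frac{h(u)-h(-u)}2=u\,\frac{h'(u)+h'(-u)}2
-u^3\int_{-1}^1\frac{1-\theta^2}4h'''(\theta u)\,d\theta.
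\]
Apply this to $\partial_k\Phi$ in the $k$-th variable and use unconditionality.
With $q_k=y_k^2-1$ we obtain
\begin{equation}\label{eq:first}
\frac d{dt}\E\Phi(x^t)=-\sum_k\E\,q_k\partial_k^2\Phi
+\int_{-1}^1\frac{1-\theta^2}4\,\E\sum_ky_k^4S^\theta_{kk}\,d\theta.
\end{equation}
The last sum is at most $\|y\|_\infty^4\|S^\theta\|_1$ in absolute value.

The density of $y$ is $e^{-V}$, where $V$ is smooth and convex with bounded
Hessian. Let $P_u$ be the semigroup generated by $\Delta-\nabla V\cdot\nabla$,
and put $\mathcal K_{jk}=\int_0^{\ell^2}\partial_jP_uq_k\,du$. Integration by
parts gives
\[
\E\,q_k\partial_k^2\Phi=\sum_j\E\,\mathcal K_{jk}\,\partial_j\partial_k^2\Phi
+\E\,(P_{\ell^2}q_k)\,\partial_k^2\Phi.
\]
Since $\E q_k=0$, Theorem \ref{thm:lc}(ii) gives
$\|P_{\ell^2}q_k\|_{L^2}\le Ce^{-c\ell}$, so the last term is negligible. The
semigroup commutes with sign changes, hence $\mathcal K_{jk}$ is odd in $y_j$. We
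may therefore replace $\partial_j\partial_k^2\Phi$ by its odd part in $y_j$. This
yields
\begin{equation}\label{eq:second}
\sum_{j,k}\E\,\mathcal K_{jk}\,\partial_j\partial_k^2\Phi
=\frac12\int_{-1}^1\E\sum_{j,k}y_j\mathcal K_{jk}S^\theta_{jk}\,d\theta.
\end{equation}
The inner sum is at most $\|y\|_\infty\|\mathcal K\|\|S^\theta\|_1$ in absolute
value.

Convexity of $V$ gives $|\nabla P_uh|\le P_u|\nabla h|$, see
\cite[Section 3.2]{BGL}. Applying this to $h=\sum_kw_kq_k$ for all unit vectors
$w$, we get
\[
\|\mathcal K(y)\|\le2\int_0^{\ell^2}(P_u\|\cdot\|_\infty)(y)\,du.
\]
The right side has $L^p$ norm at most $C_p\ell^2\log n$, so
$\|\mathcal K\|\prec1$. This bounds \eqref{eq:first} and \eqref{eq:second} on an
overwhelming event. The complement is negligible because $\Phi$ is tame.
\end{proof}

For tame $\Phi$ we have $\E\Phi(x^t)-\E\Phi(g)=O(n^{-D})$ when $t\ge\ell$. So we
only ever integrate over times $t\le\ell$.

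\begin{corollary}[Comparison of laws and of tails]\label{cor:compare}
Let $f$ be real and tame, and let $n^{-2}\le\theta\le1$. Assume that
$[f]_\infty\prec a$ and $[f]_1\prec\theta a$ at $x^t$, uniformly in $t$.
\begin{itemize}
\item[(a)] If $a\ge1$ and $\phi$ is a fixed smooth function with bounded
derivatives, then $\E\phi(f(x))-\E\phi(f(x^t))\prec\min(t,1)\,\theta a^4$ for
$0<t\le\infty$.
\item[(b)] If $a=1$ and $f(g)\prec b$, then $f(x)\prec b+\theta^{1/4}$.
\end{itemize}
\end{corollary}

\begin{proof}
Part (a) follows from \eqref{eq:chain} and Proposition \ref{prop:stein}. For (b),
let $p\ge4$ be even and put $b_0=n^{3\eps}\theta^{1/4}$. For $1\le r\le4$ we have
$n^\eps\theta\le n^{-2\eps}b_0^r$. So \eqref{eq:chain} gives
$[f^p]_1\le C_pn^{-2\eps}(|f|+b_0)^p$ on an overwhelming event. Hence
$|\frac d{dt}\E f^p|\le C_pn^{-\eps}(\E f^p+b_0^p)$. Gronwall's lemma gives
$\E f(x)^p\le2\,\E f(g)^p+2b_0^p$, and Markov's inequality finishes the proof.
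\end{proof}

\section{Proof of the main results by reduction to resolvent and singular values
bounds}\label{sec:reduction}

It is convenient to remove the trace. Write $B^\circ=B-(\tr B)\id$. By Theorem
\ref{thm:lc}(i) we have $\tr X\prec1/n$. So $X-z$ and $X^\circ-z$ differ by a
real shift of $z$ of size $\prec1/n$. In particular, Theorem \ref{thm:gin}(i)
holds for $W^\circ$, and so do (ii) and (iii) with the thresholds halved.

From now on $s_i=s_i(X^\circ-z)$ and
\[
G_z(\eta)=(\widehat{X^\circ-z}-i\eta)^{-1},\qquad
F_{z,\eta}=\sum_i\log(s_i^2+\eta^2),\qquad M_z(\eta)=F_{z,2\eta}-F_{z,\eta}.
\]
We regard these as functions of the coefficient vector. They are tame for
$\eta\ge n^{-2}$. The quantity $M_z(\eta)$ counts small singular values: it
increases with $\eta$, it is comparable to $\sum_i\eta^2/(s_i^2+\eta^2)$, and it
exceeds $1/2$ if $s_n\le\eta$. For $\eta\le\eta_1\le1$ one checks term by term
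that
\begin{align}
0\le F_{z,\eta}-F_{z,0}&\le CM_z(\eta)\big(1+\log_+(1/s_n)\big),
\label{eq:crude}\\
M_z(\eta)+F_{z,\eta}-F_{z,0}&\le C(\eta/\eta_1)^2M_z(\eta_1)
\qquad\text{if }s_n\ge\eta_1.\label{eq:gap}
\end{align}
For $\eta\le1$ we also define the block diagonal matrix
\[
\Gamma_z(\eta)=\id+\sum_{l\ge0,\ 2^l\eta\le1}\Im G_z(2^l\eta)
=\begin{pmatrix}\Gamma_1&0\\0&\Gamma_2\end{pmatrix}.
\]
Summing over $l$ for each singular value shows that, for $\eta\le\eta'\le1$,
\begin{equation}\label{eq:Gamma}
\tfrac15|G_z(\eta)|\preceq\Gamma_z(\eta)\preceq\id+C|G_z(\eta)|,\qquad
\Gamma_z(\eta)\preceq C\frac{\eta'}\eta\,\Gamma_z(\eta').
\end{equation}

Here are the five lemmas. Throughout, $|z|\le R$. The first one is the main
estimate.

\begin{lemma}[Weighted Hilbert--Schmidt bound]\label{le:weight}
Let $1/n\le\eta\le1$. Then $\Tr\Gamma_z(\eta)\prec n$, and
$\|\Gamma_1^{1/2}B\Gamma_2^{1/2}\|_\HS\prec1$ for every deterministic real
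traceless $B$ with $\|B\|_\HS\le1$. If $|z|\le1-\omega$ with $\omega>0$ fixed,
the last bound also holds for $B=\id/\sqrt n$.
\end{lemma}

\begin{lemma}[Derivatives of log-determinants]\label{le:deriv}
The following bounds hold at $x$.
\begin{itemize}
\item[(a)] $[F_{z,\eta}]_\infty\prec1+(n\eta)^{-4}$ for $n^{-21/20}\le\eta\le1$.
\item[(b)] $[F_{z,\eta}-F_{z,\eta'}]_1^2\prec
n^{-1}+n^{-1}\int_\eta^{\eta'}M_z(u)u^{-2}\,du$ for $1/n\le\eta\le\eta'\le1$.
\item[(c)] $[F_{z,\eta}-F_{z',\eta}]_1\prec n^{-1/6}$ for $\eta=n^{-1/20}$ and
$|z-z'|\le Cn^{-1/2}$.
\end{itemize}
\end{lemma}

\begin{lemma}[Regularity]\label{le:regular}
The last sentence of Theorem \ref{thm:osman} holds with $X$ in place of $W$.
\end{lemma}

\begin{lemma}[Extreme singular values]\label{le:extreme}
The event $\|X\|\le C$ is overwhelming. For each fixed $p$, the norm of
$z\mapsto\log_+(1/s_n)$ in $L^p(\{|z|\le R\})$ is $\prec1$.
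\end{lemma}

The last lemma concerns singular values below their typical spacing $1/n$. It is
essential that the bound loses no power of $t_*$. Put $\alpha=10^{-6}$ and
$\eta_*=n^{-1-\alpha}$.

\begin{lemma}[Small singular values]\label{le:small}
For $\lambda\ge0$, $D>0$ and $n\ge n_0(D,R)$,
\[
\p\Big(\sum_i\log\big(1+\eta_*^2\,s_i(X_{t_*}-z)^{-2}\big)\ge\lambda\Big)
\le4e^{-3\lambda/8}+n^{-D}.
\]
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:local}]
Lemma \ref{le:deriv}(a), Corollary \ref{cor:compare}(b) and Theorem
\ref{thm:gin}(i) give, for $1/n\le\eta\le1/2$,
\begin{equation}\label{eq:local}
F_{z,1/n}-2nU(z)\prec1,\qquad
M_z(\eta)\prec1+n\eta\big(\eta^{1/3}+(1-|z|)_+^{1/2}\big).
\end{equation}
By \eqref{eq:crude} and Lemma \ref{le:extreme}, the function $F_{z,0}-2nU(z)$ has
$L^p$ norm $\prec1$ on any fixed disc. Since $U$ is Lipschitz and
$\tr X\prec1/n$, the same holds for $\log|\det(X-z)|-nU(z)$. The difference in
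(a) is the integral of this function against $\Delta f/(2\pi n)$. H\"older's
inequality proves (a).

Let $|z|\ge1-Kn^{-1/2}$ with $K$ fixed. By \eqref{eq:local} we have
$M_z(n^{-3/4})\prec1$. Inserting \eqref{eq:local} into Lemma \ref{le:deriv}(b)
gives
\begin{equation}\label{eq:edgegain}
[F_{z,\eta}-F_{z,\eta'}]_1\prec n^{-1/120},\qquad
n^{-19/20}\le\eta\le\eta'\le n^{-1/20}.
\end{equation}
Suppose now that $|z|\ge1+n^{-1/2+\eps}$, and take $f=M_z(n^{-9/10})$. Theorem
\ref{thm:gin}(ii) and \eqref{eq:gap} give $f(g)\prec n^{-3/10}$. By
\eqref{eq:edgegain} and Corollary \ref{cor:compare}(b), $f(x)\prec n^{-1/480}$.
Hence $s_n>n^{-9/10}$ is overwhelming. A net in $z$ and the bound $\|X\|\le C$
show that $X$ has no eigenvalue of modulus at least $1+n^{-1/2+\eps}$. The lower
bound in (b) follows from (a), applied to a bump function at the point $1$.

For (c) we may assume that $b$ is real. Apply Lemma \ref{le:weight} with
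$\eta=1/n$ and $B=ab^T$, where $a\perp b$ is a real unit vector. Since
$\Gamma_1\succeq\id$, we get $\langle b,\Gamma_2b\rangle\prec1$ for all $z$
simultaneously. If $X^\circ v=zv$ and $|v|=1$, then $\Gamma_2\succeq n\,vv^*$.
This proves (c).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:univ}]
Let $D_n$ be the disc of center $z_0$ and radius $Kn^{-1/2}$, with $K$ large in
terms of $\varphi$. By Theorem \ref{thm:local}(a) it contains $\prec1$
eigenvalues. Hence $L(X)-L(X^\circ)\prec n^{-1/2}$, and we may work with
$X^\circ$. Fix a smooth $\chi\colon\R\to[0,1]$ which vanishes on
$(-\infty,1/4]$ and equals one on $[1/2,\infty)$.

\medskip
\noindent\textit{Step 1. Regularization.}
Let $\psi$ be smooth and supported in $D_n$, with $|\Delta\psi|\le n^{1+a}$. Put
$L_\eta=\frac1{4\pi}\int\Delta\psi(z)F_{z,\eta}\,dz$. Then $L_0$ is the sum of
$\psi$ over the eigenvalues of $X^\circ$. Suppose that for some $\eta_1\le1$ and
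$c>0$,
\begin{equation}\label{eq:remove}
M_z(\eta_1)\prec1\text{ on }D_n,\qquad
\int_{D_n}\p(s_n\le\eta_1)\,dz\le n^{-1-a-c},\qquad\eta\le n^{-a/2-c}\eta_1.
\end{equation}
Then $L_\eta-L_0\to0$ in probability. Indeed, by \eqref{eq:gap} the set where
$s_n>\eta_1$ contributes $\prec n^{-2c}$. With probability tending to one, the
rest of $D_n$ has area at most $n^{-1-a-c/2}$. By \eqref{eq:crude}, Lemma
\ref{le:extreme} and H\"older's inequality it then contributes
$\prec n^{1+a}n^{-(1+a+c/2)(1-1/p)}$, which is a negative power of $n$ for large
$p$.

\medskip
\noindent\textit{Step 2. The edge.}
Let $|z_0|=1$ and $\psi(z)=\varphi(\sqrt n(z-z_0))$. Take $\eta_1=n^{-9/10}$,
$\eta=n^{-19/20}$ and $\eta'=n^{-1/20}$. For $W$, Theorem \ref{thm:gin}(iii) and
\eqref{eq:gap} give $\E\chi(M_z(\eta_1))\le Cn^{-1/10}$ on $D_n$. By
\eqref{eq:edgegain} and Corollary \ref{cor:compare}(a), every admissible $X$
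satisfies
\[
\p(s_n\le\eta_1)\le\E\chi(M_z(\eta_1))\prec n^{-1/120}.
\]
Thus \eqref{eq:remove} holds with $a=c=\alpha$. Since $\int\Delta\psi=0$,
\[
4\pi L_\eta=\int\Delta\psi(z)
\big((F_{z,\eta}-F_{z,\eta'})+(F_{z,\eta'}-F_{z_0,\eta'})\big)\,dz.
\]
Here $\int|\Delta\psi|\le C$. So Lemma \ref{le:deriv} and \eqref{eq:edgegain}
give $[L_\eta]_\infty\prec1$ and $[L_\eta]_1\prec n^{-1/120}$. Corollary
\ref{cor:compare}(a) with $t=\infty$ proves the theorem at the edge.

\medskip
\noindent\textit{Step 3. Small singular values in the bulk.}
From now on $|z_0|<1$. Put $\eta=n^{-50\alpha}\eta_*$ and
$T_z=F_{z,\eta_*}-F_{z,0}$. Let $I$ be a horizontal segment of length
$O(n^{-1/2})$ meeting $D_n$. We claim that, for both $X$ and $X_{t_*}$,
\begin{equation}\label{eq:T}
\int_I\p(T_z\ge\lambda)\,|dz|\le Cn^{-1/2}e^{-3\lambda/8},\qquad
0\le\lambda\le60\alpha\log n.
\end{equation}
For $X_{t_*}$ this is Lemma \ref{le:small} integrated over a slightly longer
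segment, because removing the trace shifts $z$ horizontally by $\prec1/n$.

For $X$, put $T'_z=F_{z,\eta_*}-F_{z,\eta}\le T_z$. On an overwhelming event,
$T_z\ge\lambda$ implies $T_z'\ge\lambda-1$. Indeed, if
$s_n\le n^{-40\alpha}\eta_*$ then $T'_z\ge\log(n^{80\alpha}/2)$. Otherwise
$T_z-T'_z\prec n^{-20\alpha}$, by \eqref{eq:gap} and $M_z(1/n)\prec1$. Lemma
\ref{le:deriv}(a) gives $[T'_z]_\infty\prec n^{204\alpha}$. So the expectations
of $\chi(T'_z-\lambda+2)$ for $X$ and for $X_{t_*}$ differ by
$\prec t_*n^{816\alpha}\le n^{-1/250}$. This proves \eqref{eq:T}.

\medskip
\noindent\textit{Step 4. Separation from the real axis.}
Let $z_0$ be real and $h=n^{-1/2-10\alpha}$. We show that, with probability
tending to one, neither $X^\circ$ nor $X_{t_*}^\circ$ has an eigenvalue
$\mu\in D_n$ with $0<|\Im\mu|\le h$.

Write $Y=X^\circ-z$. By Lemma \ref{le:weight} with $B=\id/\sqrt n$ and by
\eqref{eq:Gamma}, simultaneously for all $z$ near $z_0$,
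\[
\Delta_zF_{z,\eta_*}=4\eta_*^2\Tr(YY^*+\eta_*^2)^{-1}(Y^*Y+\eta_*^2)^{-1}
\prec n^{1+2\alpha}.
\]
So the mean of $F_{\cdot,\eta_*}$ on a circle of radius $r=n^{-1/2-2\alpha}$
exceeds its value at the center by at most one. Suppose that $\mu$ exists, and
let $z$ be real with $|z-\Re\mu|\le h$. Both $\mu$ and $\bar\mu$ are within $2h$
of $z$. Jensen's formula and $F_{\cdot,0}\le F_{\cdot,\eta_*}$ then give
\[
T_z\ge4\log\frac r{2h}-1\ge30\alpha\log n.
\]
This holds on a real interval of length $2h$. By \eqref{eq:T}, the probability of
that is at most $Ch^{-1}n^{-1/2-45\alpha/4}=Cn^{-5\alpha/4}$. The same argument
applies to $X_{t_*}$.

\medskip
\noindent\textit{Step 5. Conclusion in the bulk.}
For non-real $z_0$ take $\psi$ as in Step 2. For real $z_0$ take
\[
\psi(z)=\varphi_0(\sqrt n(\Re z-z_0))\big(1-\chi(|\Im z|/h)\big)
+\varphi_1(\sqrt n(z-z_0)).
\]
By Step 4, $L_0=L(X^\circ)$ with probability tending to one, and likewise for
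$X_{t_*}$. In both cases $|\Delta\psi|\le n^{1+21\alpha}$. Put
$\eta_1=n^{-30\alpha}\eta_*$. If $s_n\le\eta_1$ then $T_z\ge60\alpha\log n$. So
\eqref{eq:T} gives \eqref{eq:remove}, with $a=21\alpha$ and $c=\alpha$, for $X$
and for $X_{t_*}$.

We have $[L_\eta]_\infty\prec n^{225\alpha}$ and $t_*n^{900\alpha}\le n^{-1/250}$.
Corollary \ref{cor:compare}(a) therefore gives
$\E e^{iL(X)}-\E e^{iL(X_{t_*})}\to0$. Finally $X_{t_*}=e^{-t_*}X+\sigma W$. By
Lemma \ref{le:regular} and Theorem \ref{thm:osman}, applied conditionally on $X$,
the expectation $\E e^{iL(X_{t_*})}$ has the same limit along every sequence of
admissible matrices. Since $W$ is admissible, the proof is complete.
\end{proof}

\section{Proof of resolvent bounds}\label{sec:resolvent}

Put $J_k=n^{-1/2}\widehat{E_k^\circ}$, so that $\partial_kG=-GJ_kG$ and
$\partial_kF=\Tr GJ_k$. For all $2n\times2n$ matrices $P,P'$,
\begin{equation}\label{eq:bessel}
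\sum_k|\Tr PJ_k|^2\le\frac2n\|P\|_\HS^2,\qquad
\sum_k\|PJ_kP'\|_\HS^2\le\frac2n\|P\|_\HS^2\|P'\|_\HS^2.
\end{equation}
The first bound is Bessel's inequality. The second follows by applying the first
to each entry of $PJ_kP'$. The next lemma provides the Gram structure mentioned
in the introduction.

\begin{lemma}[Traces of words]\label{le:word}
Let $S_{jk}=\Tr(A_1\cdots A_m)$ with $m\ge2$, where each letter $A_i$ is a matrix
depending on at most one of the indices $j,k$. Then
$\gamma_2(S)\le\prod_i\max\|A_i\|_\HS$, each maximum being over the relevant
index. Moreover $N^{-1}\|S\|_1$ is bounded by the same product with any one
maximum replaced by the quadratic mean.
\end{lemma}

\begin{proof}
Split the letters into a $j$-group and a $k$-group, placing constant letters in
either. If one group is empty, use $|\Tr(A_1\cdots A_m)|\le\prod_i\|A_i\|_\HS$.
Otherwise multiply together cyclically adjacent letters of the same group. The
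trace becomes $\Tr(P_1P_1'\cdots P_rP_r')$, with the $P_i$ depending only on $j$
and the $P_i'$ only on $k$. This is the pairing of
$\xi_j=P_1\otimes\cdots\otimes P_r$ with a vector $\zeta_k$ obtained from
$P_1'\otimes\cdots\otimes P_r'$ by a fixed permutation of coordinates. The length
of each vector is at most the product of the Hilbert--Schmidt norms of the
letters in its group. Both claims follow.
\end{proof}

Fix a point $y\in\R^N$ and a matrix $\Gamma\succeq\id$. Write
$\widetilde B=\Gamma^{1/2}B\Gamma^{1/2}$ and
\[
\Lambda=\max\Big\{\sqrt n\max_k\|\widetilde J_k\|_\HS,\
\frac{\Tr\Gamma}{2n}\Big\}\ge1.
\]
We say that $\Gamma$ \emph{controls} a resolvent $G$ if
$\Theta=\Gamma^{-1/2}G(y)\Gamma^{-1/2}$ has norm at most $5$. By
\eqref{eq:Gamma}, $\Gamma_z(\eta)$ controls $G_z(\pm\eta')$ for all
$\eta'\ge\eta$.

\begin{lemma}[Deterministic bounds]\label{le:det}
Assume that $\Lambda\le n^{1/10}$. Let $G,G'$ be resolvents controlled by
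$\Gamma$, let $F,F'$ be the corresponding log-determinants, and let $B$ be a
fixed Hermitian matrix. At the point $y$:
\begin{itemize}
\item[(i)] $[\Tr GB]_\infty\le C\Lambda^4\|\widetilde B\|_\HS$.
\item[(ii)] $[F]_\infty\le C\Lambda^4+\sqrt n\max_k|\Tr GJ_k|$.
\item[(iii)] If $\|\Gamma\|\le Cn$ and $d=\|\Gamma^{-1/2}(G-G')\|_\HS$, then
$[F-F']_1\le C\ell\Lambda^5(1+d)/\sqrt n$.
\item[(iv)] Let $1/n\le\eta\le1$ and $f=\Tr(\Gamma_z(\eta)B)^2$. If $\Gamma$ is
the value of $\Gamma_z(\eta)$ at $y$, then $[f]_\infty\le C\ell\Lambda^4f$ and
$[f]_1\le C\ell^2\Lambda^5(n\eta)^{-1/2}f$.
\end{itemize}
\end{lemma}

\begin{proof}
For $s\in[-\ell,\ell]^N$, the resolvent identity gives
\[
\Gamma^{-1/2}G(y+s_je_j)\Gamma^{-1/2}
=(\id+s_j\Theta\widetilde J_j)^{-1}\Theta=\Theta+Z_j,\qquad
\|Z_j\|_\HS\le\frac{C\ell\Lambda}{\sqrt n}\le1.
\]
Differentiate any of our functions $a$ times in $y_j$ and $b$ times in $y_k$,
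evaluate at $y+s_je_j$, and substitute this formula for each resolvent. We obtain
a sum of traces of words. Each word has $a$ letters $\widetilde J_j$, $b$ letters
$\widetilde J_k$, one letter $\widetilde B$ for each $B$ in the function, and
possibly some letters $Z_j$. The factors $\Theta$ are absorbed into neighbouring
letters at the cost of a constant. Each $\widetilde J$ has Hilbert--Schmidt norm
at most $\Lambda/\sqrt n$. In (i)--(iii) the number of words is bounded.

Lemma \ref{le:word} now gives (i). It also gives (ii), since the only one-letter
words are $\Tr GJ_j$ and $\Tr GJ_k$.

In (iii), the words containing some $Z_j$ contribute at most
$C\ell\Lambda^5/\sqrt n$. Pair the other words of $F$ with those of $F'$ and
telescope. Each resulting word contains a letter $(\Theta-\Theta')\widetilde J$.
By \eqref{eq:bessel},
\[
\frac1N\sum_k\|(\Theta-\Theta')\widetilde J_k\|_\HS^2
\le\frac{2d^2\Tr\Gamma}{n^3}\le\frac{4\Lambda d^2}{n^2},\qquad
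\frac1N\sum_k|\Tr(G-G')J_k|^2\le\frac{Cd^2}{n^2}.
\]
The first bound and Lemma \ref{le:word} handle the words with at least two
letters. The second bound handles the one-letter words.

In (iv) we have $f=\|\widetilde B\|_\HS^2$. Each $\Gamma_z(\eta)$ is a combination
of $O(\log n)$ controlled resolvents and of
$\id=\Gamma^{1/2}\Gamma^{-1}\Gamma^{1/2}$, where $\|\Gamma^{-1}\|\le1$. So there
are $O(\ell)$ words, each with two letters $\widetilde B$. This gives the bound on
$[f]_\infty$. For $[f]_1$, a word containing some $Z_j$ gains a factor
$C\ell\Lambda/\sqrt n$. Every other word contains, cyclically, a product
$\widetilde B\Theta\widetilde J$. Treat this product as one letter; at least two
letters remain. Since $\|\Gamma\|\le C/\eta$, \eqref{eq:bessel} gives
\[
\frac1N\sum_k\|\widetilde B\Theta\widetilde J_k\|_\HS^2
\le\frac{Cf\,\|\Gamma\|\Tr\Gamma}{n^3}\le\frac{C\Lambda}{n\eta}\cdot\frac fn.
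\]
The second claim of Lemma \ref{le:word} completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{le:weight}]
Put $f=\Tr(\Gamma_z(\eta)\widehat B)^2=2\|\Gamma_1^{1/2}B\Gamma_2^{1/2}\|_\HS^2$,
and let $\Lambda(\eta)$ correspond to $\Gamma=\Gamma_z(\eta)$. Since $(E_k)$ is
an orthonormal basis and $\Tr\Gamma_1=\Tr\Gamma_2$,
\[
\sum_k\|\widetilde J_k\|_\HS^2
=\frac2n\Big(\Tr\Gamma_1\Tr\Gamma_2-\frac1n\Tr\Gamma_1\Gamma_2\Big)
\ge\frac{(\Tr\Gamma)^2}{4n}.
\]
So the first term in the definition of $\Lambda(\eta)$ is the larger one.
Consequently, the bound $f\prec1$ for $B=E_1^\circ,\ldots,E_N^\circ$ implies
$\Lambda(\eta)\prec1$ and $\Tr\Gamma\prec n$.

\medskip
\noindent\textit{Step 1. The Gaussian case.}
For $W$, Theorem \ref{thm:gin}(i) gives $\Tr\Gamma\prec n$. The law of $W^\circ$
is invariant under conjugation by $SO(n)$, so we may replace $B$ by $OBO^T$ with
$O$ uniform and independent. For traceless $B$, apply Lemma \ref{le:haar} to each
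entry of $\Gamma_1^{1/2}OBO^T\Gamma_2^{1/2}$. This gives
$f\prec n^{-2}\Tr\Gamma_1\Tr\Gamma_2\prec1$.

For $B=\id/\sqrt n$, let $w_1\ge\cdots\ge w_n$ be the common eigenvalues of
$\Gamma_1$ and $\Gamma_2$. Then $w_i\le\Tr\Gamma/i\prec n/i$. Theorem
\ref{thm:gin}(iv) gives
\[
\Tr\Gamma_1\Gamma_2=\sum_{i,j}w_iw_j|\langle u_i,v_j\rangle|^2
\prec\frac{(\Tr\Gamma)^2}n+\sum_i\frac{w_i^2i^2}{n^2}
+\Tr\Gamma\max_{i>cn}w_i\prec n.
\]
We use this first for $W$, simultaneously in $z$, and then shift $z$ to pass to
$W^\circ$.

\medskip
\noindent\textit{Step 2. Induction on the scale.}
Fix a small $\eps>0$ and put $\delta=\eps/100$. The bound $f\prec1$ is trivial
for $\eta=1$. Let $\eta\ge n^{-1+\eps}$, and assume that the lemma holds at the
scale $\min(n^\delta\eta,1)$ for all admissible matrices. By \eqref{eq:Gamma},
the event $\Lambda(\eta)\le n^{2\delta}$ is overwhelming for each $X_t$. On this
event, Lemma \ref{le:det}(iv) and \eqref{eq:chain} give, for integers $p\ge4$,
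\[
[f^p]_1\le C_p\ell^5\Lambda(\eta)^{17}(n\eta)^{-1/2}f^p\le n^{-\eps/7}f^p.
\]
Proposition \ref{prop:stein} yields
$|\frac d{dt}\E f^p|\le n^{-\eps/10}\E f^p+n^{-1}$. By Gronwall's lemma,
$\E f(x)^p\le2\,\E f(g)^p+1$. With Step 1 this gives $f\prec1$ at the scale
$\eta$.

After at most $1/\delta$ steps we reach all $\eta\ge n^{-1+\eps}$. For
$1/n\le\eta\le n^{-1+\eps}$, \eqref{eq:Gamma} then gives $f\prec n^{2\eps}$.
Since $\eps$ is arbitrary, the lemma follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{le:deriv}]
For (a) and (b) we use $\Gamma=\Gamma_z(\eta)$. By Lemma \ref{le:weight} and
\eqref{eq:Gamma}, $\Lambda\prec1+(n\eta)^{-1}$.

First let $\eta\ge1/n$, and put $f=\sqrt n\Tr G_z(\eta)J_k$. Lemma
\ref{le:det}(i) gives $[f]_\infty\prec1$. Also
$\|G_z(\eta)\|_\HS^2\le\Tr\Gamma/\eta\prec n^2$. Conjugation invariance and Lemma
\ref{le:haar} therefore give $f(g)\prec1$. By Corollary \ref{cor:compare}(b),
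$f(x)\prec1$. Now (a) follows from Lemma \ref{le:det}(ii).

For $\eta<1/n$ we have $G_z(\eta)-G_z(1/n)=i(\eta-1/n)G_z(\eta)G_z(1/n)$, and
these matrices commute with $\Gamma$. Hence
\[
|\Tr(G_z(\eta)-G_z(1/n))J_k|\le\frac Cn\|G_z(1/n)\|_\HS\|\widetilde J_k\|_\HS
\prec\frac\Lambda{\sqrt n},
\]
and (a) follows in the same way.

For (b) apply Lemma \ref{le:det}(iii). Here
\[
d^2\le10\Tr|G_z(\eta)-G_z(\eta')|\le10\int_\eta^{\eta'}\|G_z(u)\|_\HS^2\,du
\le C\int_\eta^{\eta'}M_z(u)u^{-2}\,du.
\]
For (c) apply it with $\Gamma=\eta^{-1}\id$. Then $\Lambda\le\sqrt2\,n^{1/20}$ and
$d\le C\sqrt n\,|z-z'|\eta^{-3/2}\le Cn^{3/40}$. The resulting bound is
$C\ell n^{-7/40}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{le:regular}]
Let $h$ be $\tr G_z(\eta)B$ or $\tr G_z(\eta)BG_{z'}(\eta')B'$. Here
$\|B\|,\|B'\|\le1$, the parameters are bounded, and $\eta,\eta'\ge n^{-1/100}$.
Expand the derivatives of $h$ into words as in Lemma \ref{le:det}, with
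$\Gamma=n^{1/100}\id$. Count $\widetilde B$ as a letter, of Hilbert--Schmidt norm
at most $n^{1/100}\sqrt{2n}$, and absorb $\widetilde B'$ into a neighbour. This
gives $[h]_\infty\le Cn^{-0.44}$.

The function $h$ is $Cn^{-0.97}$-Lipschitz, so $h(g)-\E h(g)\prec n^{-0.97}$ by
Gaussian concentration. Corollary \ref{cor:compare}(b), applied to the real and
imaginary parts of $n^{0.44}(h-\E h(g))$, gives $h(x)-h(g)\prec n^{-0.44}$. This
holds simultaneously in $z,z',\eta,\eta'$. It remains true when the traces of the
two matrices are restored and both are multiplied by $e^{-t_*}$.

Each left side in \eqref{eq:reg1}--\eqref{eq:reg3} is such a quantity $h$ times a
bounded factor. For $|z'|\le2$ and $\eta'\le10$, all the thresholds are at least
$cn^{-1/100}$. So in this range the inequalities pass from $e^{-t_*}W$ to
$e^{-t_*}X$ after doubling $C_0$. The norm bound is Lemma \ref{le:extreme}. In the
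remaining range of \eqref{eq:reg3}, use
$Q_{z'}(\eta')\succeq((|z'|+C)^2+\eta'^2)^{-1}\id$ and the lower bound on
$\eta\tr\widetilde Q_z(\eta)=\eta\tr Q_z(\eta)$.

Finally, \eqref{eq:reg1} shows that $\partial_\eta\tr Q=-2\eta\tr Q^2$ is of order
$-\eta^{-2}$. So the values of $\eta$ in the definition of $\varsigma$ for the
two matrices, both of order $t_*$, differ by $\prec n^{-0.43}$. Each trace in
$\varsigma$ is of the form $h$ times a factor $O(n^{0.02})$. These traces and
their derivatives in $\eta$ are $O(n^{0.05})$, and $\tr Q^2\ge c$. Hence
$\varsigma(e^{-t_*}X)-\varsigma(e^{-t_*}W)\to0$ in probability.
\end{proof}

\section{Proof of singular values bounds}\label{sec:singular}

\begin{proof}[Proof of Lemma \ref{le:extreme}]
A symmetric exponential variable of variance one has the law of
$\sqrt{\tau_k}\,g_k$, with $\tau_k$ standard exponential. By Theorem
\ref{thm:lc}(iii), $\E\|X\|\le C\,\E\|Z\|$ for $Z=\sum_kg_kZ_k$ and
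$Z_k=\sqrt{\tau_k/n}\,E_k$. Given $\tau$, the covariance matrix of the entries of
$Z$ has norm $v^2=\max_k\tau_k/n$. The bound of Bandeira, Boedihardjo and van
Handel \cite{BBvH} gives
\[
\E_g\|Z\|\le C\Big(\Big\|\sum_kZ_kZ_k^T\Big\|^{1/2}
+\Big\|\sum_kZ_k^TZ_k\Big\|^{1/2}+v\log^{3/2}n\Big).
\]
Independent positive semidefinite $n\times n$ matrices $P_k$ satisfy
\cite{Tropp}
\[
\E\Big\|\sum_kP_k\Big\|\le C\Big\|\sum_k\E P_k\Big\|+C\log n\ \E\max_k\|P_k\|.
\]
Since $\sum_kE_kE_k^T=\sum_kE_k^TE_k=n\,\id$, we conclude that $\E\|X\|\le C$. The
norm $\|X\|$ is $n^{-1/2}$-Lipschitz in $x$, so Theorem \ref{thm:lc}(ii) gives
the first claim.

Let $\rho$ be the density of $x$. It is even and unimodal along each coordinate
line. So the measure $\partial_k\rho$ has total variation equal to twice the
density of $x_k$ at zero, which is at most $C$. For any unit vector $\theta$, the
total variation of $\partial_\theta\rho$ is then at most $C\sqrt N=Cn$. Hence a
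set which meets every line parallel to $\theta$ in length at most $u$ has
probability at most $Cnu$.

Choose $\theta$ so that only the entry $X_{ab}$ varies along these lines. By
Cramer's rule, on each line the $(b,a)$ entry of $(X-z)^{-1}$ is either zero or
of the form $1/(X_{ab}-w)$ with $w$ constant. Its modulus thus exceeds $1/u$ with
probability at most $Cn^{3/2}u$. A union bound gives
$\p(s_n(X-z)\le u)\le Cn^{9/2}u$. So the $p$-th moment of $\log_+(1/s_n(X-z))$ is
at most $C_p\log^pn$, for every $p$. Integrate over $|z|\le R+1$, apply Markov's
inequality with large $p$, and shift $z$ by $\tr X$.
\end{proof}

The last proof refines the argument of Sankar, Spielman and Teng \cite{SST}, who
test the inverse matrix on a Gaussian vector. We use a Gaussian vector whose
covariance is adapted to $X$, which removes the loss of $1/\sigma$.

\begin{proof}[Proof of Lemma \ref{le:small}]
Put $Y_0=e^{-t_*}X-z$, $Y=Y_0+\sigma W$ and $\zeta=n^{\alpha/2}t_*$. Denote the
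sum in the statement by $T$. Let $G_0=(\widehat{Y_0}-i\zeta)^{-1}$, and let
$P_1,P_2$ be the two blocks of the block diagonal matrix $|G_0|$. By Lemma
\ref{le:weight}, the event $\Tr P_1=\Tr P_2\le n^{1+\alpha/4}$ is overwhelming.
We condition on such an $X$.

\medskip
\noindent\textit{Step 1. Locating the small singular vectors.}
We have $\|P_i\|\le1/\zeta$. Chevet's inequality and Gaussian concentration give,
on an overwhelming event $\Omega$,
\[
\sigma\|P_1^{1/2}WP_2^{1/2}\|\le C\sigma\Big(\frac{n^{\alpha/4}}\zeta\Big)^{1/2}
\le\frac12.
\]
On $\Omega$, the matrix $|G_0|^{1/2}(\widehat Y-i\zeta)|G_0|^{1/2}$ is within
$1/2$ of a unitary matrix, so its inverse has norm at most $2$. Therefore
$\Im(\widehat Y-i\zeta)^{-1}\preceq2|G_0|$. With the real matrix
$\Sigma=(P_1+\overline{P_1})/2$, the first block of this inequality gives
$\zeta(YY^*+\zeta^2)^{-1}\preceq4\Sigma$.

Put $S=Y^{-1}\Sigma(Y^{-1})^*$. Then $4\zeta S$ dominates a matrix with
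eigenvalues $s_i(Y)^{-2}-(s_i(Y)^2+\zeta^2)^{-1}$. Since
$n\eta_*^2/\zeta^2\to0$, on $\Omega$ we have
\begin{equation}\label{eq:det}
e^T\le2\det(\id+4\eta_*^2\zeta S)
=2\sum_{k=0}^n(4\eta_*^2\zeta)^k\Tr\wedge^kS.
\end{equation}

\medskip
\noindent\textit{Step 2. Fractional moments.}
Let $B$ be a fixed real $n\times k$ matrix with orthonormal columns
$b_1,\ldots,b_k$. Let $V$ be an $n\times k$ isometry onto the kernel of
$(\id-BB^T)Y$, chosen as a function of this matrix. Then $V$ is independent of
$B^TW$, and $Y^{-1}B=V(B^TYV)^{-1}$. Hence
\[
|Y^{-1}b_1\wedge\cdots\wedge Y^{-1}b_k|=|\det B^TYV|^{-1}.
\]
The modulus of the determinant is the product of the distances from each row to
the span of the previous rows. Given $V$ and the previous rows, such a distance is
at least $|m+\sigma n^{-1/2}\langle g',w\rangle|$. Here $m\in\C$ and the unit
vector $w\in\C^n$ are fixed, and $g'$ is standard Gaussian in $\R^n$. The real or
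the imaginary part of $w$ has length at least $2^{-1/2}$, so the moment of order
$-3/4$ of the distance is at most $C(\sqrt n/\sigma)^{3/4}$. By Gram--Schmidt, for
arbitrary real vectors $b_i$,
\[
\E_W|Y^{-1}b_1\wedge\cdots\wedge Y^{-1}b_k|^{3/4}
\le\prod_{i=1}^k\big(C\sqrt n\,|b_i|/\sigma\big)^{3/4}.
\]

Now let the $b_i$ be independent centered Gaussian vectors with covariance
$\Sigma$. Given $Y$, the exterior product has mean squared length
$k!\Tr\wedge^kS$. It is a vector-valued Gaussian polynomial of degree $k$. By
hypercontractivity and H\"older's inequality, its $L^2$ norm is at most $C^k$
times its $L^{3/4}$ norm. Therefore
\[
\E_W(\Tr\wedge^kS)^{3/8}\le\big(C\sqrt{n\Tr\Sigma}/\sigma\big)^{3k/4}.
\]
We have $\eta_*\sqrt{\zeta n\Tr\Sigma}/\sigma\le Cn^{-5\alpha/8}$. Raising
\eqref{eq:det} to the power $3/8$ and using subadditivity, we get
$\E_We^{3T/8}\mathbf 1_\Omega\le4$ for large $n$. Markov's inequality ends the
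proof.
\end{proof}

\end{document}
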